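\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\newcommand{\Diff}{\op{Diff}}
\newcommand{\rot}{\op{rot}}
\newcommand{\osc}{\op{osc}}
\newcommand{\eps}{\varepsilon}

\title{A Nielsen--Thurston formula for the Entov--Polterovich quasimorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Entov--Polterovich quasimorphism on the group of area-preserving diffeomorphisms of $S^2$ is the homogenization of a spectral invariant of Floer homology. We compute it by surface topology alone. When the area is concentrated on the strands of a braid, the quasimorphism is given by a finite recursion. The recursion alternates between passing to a median piece of the Nielsen--Thurston decomposition and transferring area from the one-pronged singularities of a pseudo-Anosov map to its other singularities. For an arbitrary diffeomorphism, the quasimorphism is the limit of the resulting rational numbers for the braids traced out by random points. It follows that the quasimorphism is characterized by a short list of axioms.
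\end{abstract}

\section{Introduction}

\subsection{Motivation}

Periodic Floer homology, whose index theory was developed by Hutchings \cite{hu}, is built from the periodic orbits of an area-preserving surface diffeomorphism and from holomorphic curves in $\R$ times its mapping torus. A basic problem in the subject is to find out what these curves measure in terms of the topology of the diffeomorphism.

In degree one the theory is the usual Floer homology of fixed points. Cotton-Clay \cite{cc} showed how to compute the homology groups in this degree from the Nielsen--Thurston classification. However, applications such as \cite{cghs,cpz,eh} use the action filtration and the resulting \emph{spectral invariants}. These are numbers which depend on the map itself, and on which orbits are joined by holomorphic curves. The goal of this paper is to show that in degree one on the sphere, the asymptotic spectral invariant is also computed by Nielsen--Thurston theory.

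This invariant is the Calabi quasimorphism $\zeta$ of Entov and Polterovich \cite{ep}. For an autonomous Morse Hamiltonian they proved that $\zeta$ is the value of the Hamiltonian at the median of its Reeb tree, minus its mean value. Other quasimorphisms on groups of area-preserving maps were constructed topologically by Gambaudo--Ghys \cite{gg} and Py \cite{py}, see the survey \cite{gh}. It is natural to ask for a description of the same kind for $\zeta$.

Two earlier results come closest. Humili\`ere, Le Roux and Seyfaddini \cite{hls} gave a dynamical formula and a uniqueness theorem for spectral invariants of autonomous Hamiltonians on the plane and on closed surfaces of positive genus. Connery-Grigg \cite{cg} characterized a spectral invariant of a nondegenerate Hamiltonian on a surface by a minimax over braids of capped fixed points. His result yields an expression for $\zeta$ in terms of all fixed points of all iterates, together with their actions, indices and linking. The formula proved here takes as input only a mapping class and a list of areas, and returns the exact value after finitely many steps.

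We do not treat periodic Floer homology of higher degree. Also, our formula contains no Floer theory, but we rely on Floer theory to know that it defines a quasimorphism. See \S\ref{sec:conclusion}.

\subsection{Spectral selectors}
\label{sec:selectors}

Let $S$ be the oriented two-sphere. If $\nu$ is an area form on $S$, let $G_\nu$ be the group of diffeomorphisms preserving $\nu$. This group is connected and has fundamental group $\Z/2$. Every path in it is generated by a Hamiltonian, for which our convention is $\nu(X_H,\cdot)=dH$.

Let $\tilde f$ be an element of the universal cover $\widetilde G_\nu$, generated by a Hamiltonian $H_t$ of mean zero. A \emph{capped fixed point} $(x,u)$ is a fixed point $x$ together with a disk $u$ bounded by its trajectory $x(t)$. Its \emph{action} is
\[
A(x,u)=\int_0^1H_t(x(t))\,dt+\int u^*\nu .
\]
Let $\theta(x,u)\in\R$ be the rotation number of the linearized flow, measured in full turns, in the trivialization given by $u$. Fix an area form $\omega$ of total area one.

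\begin{definition}
\label{def:selector}
A \emph{spectral selector} is a function $c:\widetilde G_\omega\to\R$ such that, for some constant $C_0$:
\begin{description}
\item{(S1)} $c$ is conjugation invariant, and $|c(\tilde f\tilde g)-c(\tilde f)-c(\tilde g)|\le C_0$.
\item{(S2)} If $\tilde g$ is generated by $K_t$, then $|c(\tilde f\tilde g)-c(\tilde f)|\le\int_0^1\osc K_t\,dt$. Here $\osc=\max-\min$.
\item{(S3)} If $\tilde g$ is generated by a Hamiltonian $K_t$ supported in a disk of area less than $1/2$, then $c(\tilde g^k)+k\int_0^1\!\int_SK_t\,\omega\,dt$ is bounded in $k$.
\item{(S4)} $c(\tilde f)=A(x,u)$ for some capped fixed point with $|\theta(x,u)|\le C_0$.
\end{description}
\end{definition}

The only input from Floer theory in this paper is that the spectral invariant of the fundamental class \cite{sch,oh} is a spectral selector. Properties (S1)--(S3) are proved in \cite{ep}. Property (S4) holds for nondegenerate $\tilde f$ because the spectral invariant is the action of a generator of fixed Conley--Zehnder index, and in general by passing to a limit.

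Fix a spectral selector and define
\[
\zeta(f)=\lim_{k\to\infty}c(\tilde f^k)/k .
\]
This is a homogeneous quasimorphism. In particular it does not depend on the lift $\tilde f$, and it is additive on commuting elements. For the Floer-theoretic selector it is, up to sign, the quasimorphism of \cite{ep}. By Moser's theorem, $c$ and $\zeta$ extend uniquely to all area forms so that they are natural under orientation-preserving diffeomorphisms and scale linearly with the form. We write $\zeta(f,\nu)$ for this extension.

\subsection{Weighted braids}

Let $P\subset S$ be a finite set. Let $\Diff(S,P)$ be the group of orientation-preserving diffeomorphisms which are the identity near $P$, and let $\Gamma(P)$ be its group of isotopy classes. We think of elements of $\Gamma(P)$ as framed pure braids. This group is generated by the Dehn twists $T_\alpha$ about simple closed curves $\alpha\subset S\setminus P$, where $T_\alpha$ turns one side of $\alpha$ once counterclockwise relative to the other. We write $T_p$ for the twist about a small circle around $p\in P$.

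A \emph{weight} is a function $a:P\to[0,\infty)$. For $V\subset S$ let $a(V)=\sum_{p\in P\cap V}a_p$, and let $|a|=a(S)$.

Represent a class $f\in\Gamma(P)$ by a diffeomorphism which preserves $\omega$ and is the identity near disjoint closed disks $U_p$ centered at the points $p\in P$. Choose $2$-forms $\sigma_p\ge0$ of integral one supported in the interior of $U_p$. Then $f$ preserves each of the area forms
\begin{equation}
\label{eqn:omegaeps}
\omega_\eps=\eps\omega+\sum_{p\in P}a_p\sigma_p,\qquad\eps>0.
\end{equation}
Thus $f$ moves disks of area roughly $a_p$ along the braid, and there is little area between the disks.

\begin{definition}
$\displaystyle Z(f,a)=\lim_{\eps\to0}\zeta(f,\omega_\eps)$.
\end{definition}

We will also use an elementary quantity. Write $f=T_{\alpha_1}^{m_1}\cdots T_{\alpha_r}^{m_r}$. Given $p\in P$, let $I_i$ be the side of $\alpha_i$ which does not contain $p$, and define
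\begin{equation}
\label{eqn:b}
b(f,a,p)=-\frac1{2|a|}\sum_{i=1}^rm_i\,a(I_i)^2 .
\end{equation}
If $a=0$ we set $b=0$. We show in \S\ref{sec:braids} that $Z$ and $b$ are well defined. We also show that $Z(f,a)$ is continuous and homogeneous of degree one in $a$, so that it is determined by its values on integer weights.

\subsection{The formula}

Let $f_0$ be a pseudo-Anosov homeomorphism of $S$ with marked points $P$. Suppose that all singularities of $f_0$ lie in $P$, and that $f_0$ fixes each point of $P$ and each prong at these points. Let $n_p\ge1$ be the number of unstable prongs at $p$. The Euler--Poincar\'e formula says that
\begin{equation}
\label{eqn:EP}
\sum_{p\in P}(n_p-2)=-4 .
\end{equation}
Blow up each point of $P$ to a circle, and isotope the map on these circles to the identity while keeping the ends of the prongs fixed. We call the resulting element of $\Gamma(P)$ an \emph{untwisted pseudo-Anosov class}. It is the lift of $f_0$ whose fractional Dehn twist coefficients are all zero.

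\begin{theorem}[Nielsen--Thurston formula]
\label{thm:main}
The function $Z$ satisfies the following rules.
\begin{description}
\item{(a)} (Powers) $Z(f^k,a)=kZ(f,a)$, and $Z$ does not change when points of weight zero are forgotten.
\item{(b)} (Disks) Let $V$ be a closed disk with $\partial V\cap P=\emptyset$ and $a(V)\le|a|/2$. Suppose that $f$ is the identity near $V$ and that $g$ is supported in the interior of $V$. Then
\[
Z(fg,a)=Z(\bar f,\bar a)+b(g,a,x).
\]
Here $(\bar f,\bar a)$ is obtained by replacing $P\cap V$ by one point of weight $a(V)$. The point $x$ is any point outside $V$, added to $P$ with weight zero if necessary.
\item{(c)} (Pseudo-Anosov classes) Let $f$ be an untwisted pseudo-Anosov class. Let $t\ge0$ be such that the numbers
\[
a'_p=a_p+t(n_p-2)
\]
are nonnegative. Then for every $p\in P$,
\[
Z(f,a)-b(f,a,p)=Z(f,a')-b(f,a',p).
\]
\end{description}
These rules determine $Z$. For integer weights they compute $Z(f,a)$ in finitely many steps, with at most $|a|/4$ uses of (c), and $Z(f,a)$ is a rational number.
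\end{theorem}

Rules (a) and (b) are the analogues of the median formula for autonomous flows. They suffice for braids of zero entropy, but they say nothing about an untwisted pseudo-Anosov class.

The new rule is (c), and the reason for it is as follows. The invariant foliation trivializes the square of the vertical tangent bundle of the mapping torus away from the singular orbits. Thus the relative first Chern class in the index formula of \cite{hu} is an intersection number with these orbits. Changing the weights as in (c) therefore changes relative actions by a multiple of the relative index. The orbit which carries the spectral invariant of $f^k$ has bounded index, so the effect disappears after homogenization. We never need to know which orbit this is. By \eqref{eqn:EP} the total area drops at each use of (c), which makes the recursion terminate.

\subsection{Arbitrary diffeomorphisms}
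\label{sec:introGeneral}

Now let $\phi\in G_\omega$, and identify $(S,\omega)$ with a round sphere. Let $x=(x_1,\ldots,x_N)$ be distinct points, and fix small disjoint round disks $D_i$ centered at them. Call $k>0$ a \emph{return time} if for each $i$ the point $\phi^k(x_i)$ lies in the concentric disk of half the radius. Almost every $x$ has infinitely many return times, by Poincar\'e recurrence.

For a return time $k$, choose a diffeomorphism $h$ supported in $\bigcup D_i$ such that $h\phi^k$ is the identity near each $x_i$. We require that under an isotopy from the identity to $h$ inside the disks, tangent vectors at $\phi^k(x_i)$ turn by an amount which is bounded independently of $k$. Let $\gamma_k(x)\in\Gamma(\{x_1,\ldots,x_N\})$ be the class of $h\phi^k$. This is the braid traced out by $x$, closed up by short paths.

\begin{theorem}[averaging]
\label{thm:average}
Let $\phi\in G_\omega$.
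\begin{description}
\item{(a)} Give each of $N$ points the weight $1/N$. There are functions $E_N\ge0$ on $S^N$ with $\int E_N\,\omega^{\otimes N}\to0$ as $N\to\infty$, such that for almost every $x$,
\[
\limsup_{k}\left|\frac{Z(\gamma_k(x),1/N)}k-\zeta(\phi)\right|\le E_N(x).
\]
Here $k\to\infty$ through return times.
\item{(b)} Let $P_n$ be finite invariant sets with invariant weights $a_n$ of total weight one, and suppose that $a_n\to\omega$ weakly as measures. Then
\[
\lim_{n\to\infty}\limsup_k\left|\frac{Z(\gamma_k(P_n),a_n)}k-\zeta(\phi)\right|=0 .
\]
\end{description}
\end{theorem}

Part (a) expresses $\zeta$ as a limit of averaged braid invariants in the style of \cite{gg}. The hypothesis of (b) can be satisfied for $C^\infty$-generic $\phi$, by \cite{pr}. Since the rules in Theorem~\ref{thm:main} do not mention the selector, we obtain:

\begin{corollary}[uniqueness]
The homogenization of every spectral selector is the Entov--Polterovich quasimorphism.
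\end{corollary}

Theorem~\ref{thm:main} is proved in \S\ref{sec:index}--\S\ref{sec:recursion}, and Theorem~\ref{thm:average} in \S\ref{sec:closing}.

\section{Action and relative index}
\label{sec:index}

\subsection{The balanced action}

Let $f\in G_\nu$, where $\nu$ has total area $M$. Adding $[S]$ to a capping increases $A$ by $M$ and $\theta$ by $2$. Hence the \emph{balanced action}
\[
B(f,\nu,x)=A(x,u)-\frac M2\theta(x,u)
\]
does not depend on $u$. It is homogeneous under iteration, so it does not depend on the lift of $f$ either.

On the group of maps which are the identity near $x$, the function $B(\cdot,\nu,x)$ is a homomorphism, because there both $A$ and $\theta$ are additive. Also $B(f,\nu,\cdot)$ is constant on any disk on which $f$ is the identity.

An area-preserving map with compact support in an open disk is generated by a Hamiltonian with compact support in that disk. Thus (S3) implies that if $g$ is supported in the interior of a disk $V$ of area less than $M/2$, then
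\begin{equation}
\label{eqn:calabi}
\zeta(g,\nu)=B(g,\nu,x)\qquad\mbox{for }x\notin V.
\end{equation}

\subsection{The mapping torus}

We use the notation of \cite[\S2]{hu}. Let $Y$ be the mapping torus of $f$ and let $E$ be its vertical tangent bundle. An $f$-invariant $2$-form on $S$ induces a closed $2$-form on $Y$, which we denote by the same letter. Fixed points of $f$ are circles in $Y$. For fixed points $x$ and $x_0$, let $H_2(Y;x,x_0)$ be the set of relative homology classes with boundary $x-x_0$. For $W$ in this set, define
\[
\rot(W)=c_1(E|_W,\tau)+\theta_\tau(x)-\theta_\tau(x_0).
\]
Here $\tau$ is a trivialization of $E$ over the two circles, and $\theta_\tau$ is the rotation number with respect to $\tau$. The sum is independent of $\tau$. Note that $2\rot(W)$ differs from the degree one relative index by a bounded amount.

A Hamiltonian generating $f$ identifies $Y$ with $S\times S^1$, and identifies $\nu$ with $\nu+dH\wedge dt$. Cappings $u$ and $u_0$ then determine a class $W\in H_2(Y;x,x_0)$, namely the one which projects to $u-u_0$, and
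\begin{equation}
\label{eqn:dictionary}
\int_W\nu=A(x,u)-A(x_0,u_0),\qquad\rot(W)=\theta(x,u)-\theta(x_0,u_0).
\end{equation}
The set of actions of capped fixed points has measure zero, see \cite{sch,oh}. So for fixed $x_0$, the set of all numbers $\int_W\nu$ has measure zero.

\subsection{Deforming the area form}

\begin{lemma}[slopes]
\label{lem:slopes}
Let $g:[0,t_0]\to\R$ be continuous, let $J\subset[-s,s]$ be finite, and let $\mathcal N\subset\R$ have measure zero. Suppose that for each $t$ there is $j\in J$ with $g(t)-jt\in\mathcal N$. Then $|g(t_0)-g(0)|\le st_0$.
\end{lemma}

\begin{proof}
Let $G(t)=g(t)-st$, and suppose that $G(t_0)>G(0)$. For $v$ in the interval $(G(0),G(t_0))$, let $t(v)$ be the first time at which $G=v$. Then $t(v)$ is increasing. Therefore the function
\[
\Phi_j(v)=g(t(v))-jt(v)=v+(s-j)t(v)
\]
satisfies $|\Phi_j(v)-\Phi_j(v')|\ge|v-v'|$. It follows that $\Phi_j^{-1}(\mathcal N)$ has measure zero. But finitely many of these sets cover the interval, a contradiction. Thus $g(t_0)-g(0)\le st_0$. Now apply the same argument to $-g$.
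\end{proof}

Let $f$, $U_p$ and $\sigma_p$ be as in \eqref{eqn:omegaeps}. Let $d_p$ be integers, let $\nu$ be an $f$-invariant area form, and suppose that
\[
\nu_t=\nu+t\sum_pd_p\sigma_p
\]
is an area form for $0\le t\le t_0$. Fix $p_0\in P$ and $x_0\in\partial U_{p_0}$. Let $Y_k$ be the mapping torus of $f^k$. If $x\notin P$ is a fixed point of $f^k$ and $W\in H_2(Y_k;x,x_0)$, let $W\cdot p$ denote the intersection number of $W$ with the circle corresponding to $p\in P$.

\begin{proposition}
\label{prop:deform}
Suppose that
\begin{equation}
\label{eqn:hyp}
\Big|\sum_pd_p(W\cdot p)+2\rot(W)\Big|\le\kappa k
\end{equation}
for every $k$, every fixed point $x$ of $f^k$ outside the interiors of the disks $U_p$, and every $W\in H_2(Y_k;x,x_0)$. Then the function
\[
F(t)=\zeta(f,\nu_t)-B(f,\nu_t,p_0)
\]
satisfies $|F(t_0)-F(0)|\le\kappa t_0$.
\end{proposition}

\begin{proof}
By Moser's theorem there is an isotopy which pulls back $\nu_t$ to a multiple of $\nu$. Conjugating $f$ by it gives a smooth path in $G_\nu$. Lifting this path, we obtain lifts $\tilde f_t\in\widetilde G_{\nu_t}$ of $f$. By (S2), $c(\tilde f_t^k)$ is continuous in $t$.

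Fix $k$. The rotation numbers of $x_0$ are integers, so we can choose cappings $u_0$ for $\tilde f_t^k$, continuously in $t$, with $\theta(x_0,u_0)\in\{0,1\}$. Then
\[
g_k(t)=c(\tilde f_t^k)-A(x_0,u_0)
\]
is continuous, and $g_k(t)/k\to F(t)$ as $k\to\infty$.

By (S4) and \eqref{eqn:dictionary}, for each $t$ there are a fixed point $x$ of $f^k$ and a class $W\in H_2(Y_k;x,x_0)$ with
\[
g_k(t)=\int_W\nu_t,\qquad|\rot(W)|\le C_0+1 .
\]
If $x\in U_p$, we can move $x$ to $\partial U_p$ along a path of fixed points, which changes neither quantity. So assume that $x$ is outside the interiors of the disks. Then $\int_W\sigma_p=W\cdot p$, and hence
\[
g_k(t)=\int_W\nu+jt,\qquad j=\sum_pd_p(W\cdot p)\in\Z .
\]
By \eqref{eqn:hyp} we have $|j|\le\kappa k+2C_0+2$. Lemma~\ref{lem:slopes} gives
\[
|g_k(t_0)-g_k(0)|\le(\kappa k+2C_0+2)t_0 .
\]
Divide by $k$ and let $k\to\infty$.
\end{proof}

\section{Comparing two invariant area forms}
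\label{sec:compare}

We next prove a general estimate for the dependence of $\zeta$ on the area form. It uses a spherical version of the angle function which appears in the linking formula for the Calabi invariant, see \cite{gg0}.

\subsection{The angle function}

Identify $(S,\omega)$ with a round sphere. Let $\widehat C$ be the oriented real blowup of $S\times S$ along the diagonal. This is a compact manifold with boundary, and it deformation retracts to the antidiagonal. So it is simply connected, and the sum $\omega_1+\omega_2$ of the two pullbacks of $\omega$ is exact on it. Choose an $SO(3)$-invariant $1$-form $\psi$ on $\widehat C$ with $d\psi=-\omega_1-\omega_2$.

Let $\eta_z$ be the restriction of $\psi$ to $\{z\}\times(S\setminus\{z\})$. This is an integrable $1$-form on $S$, and by Stokes' theorem $d\eta_z=\delta_z-\omega$ as currents. If $\nu$ is a smooth $2$-form of integral one, define
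\[
\eta_\nu=\int_S\eta_z\,\nu(dz).
\]
Then $d\eta_\nu=\nu-\omega$. The form $\eta_\nu$ is smooth, because it is the convolution over $SO(3)$ of one form $\eta_z$ with a smooth function. Also $\eta_\omega=0$, since it is a rotation invariant $1$-form on $S$.

If $f\in G_\omega$, then $f\times f$ acts smoothly on $\widehat C$ and preserves $d\psi$. Hence there is a smooth function $u_f$ on $\widehat C$ with
\[
du_f=(f\times f)^*\psi-\psi .
\]
As a function on $S\times S$, it is bounded, and it is continuous off the diagonal. Restricting to $\{z\}\times S$ and integrating over $z$ gives
\begin{equation}
\label{eqn:pullback}
f^*\eta_{f_*\nu}-\eta_\nu=d\int_Su_f(z,\cdot)\,\nu(dz).
\end{equation}
Taking $\nu=\omega$, we see that we can fix the additive constant in $u_f$ so that $\int u_f(z,y)\,\omega(dz)=0$ for all $y$. Then
\begin{equation}
\label{eqn:cocycle}
u_{fg}(z,y)=u_f(gz,gy)+u_g(z,y).
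\end{equation}
If $f$ is the time-one map of the flow $f_t$ of $H_t$, with vector field $X_t$, then Cartan's formula shows that up to a constant,
\begin{equation}
\label{eqn:cartan}
u_f=\int_0^1\big(\psi(X_t\oplus X_t)-H_t\oplus H_t\big)\circ(f_t\times f_t)\,dt .
\end{equation}
Here $(H\oplus H)(z,y)=H(z)+H(y)$. There is a constant $C$ such that at a point $(z,y)$,
\begin{equation}
\label{eqn:psiBound}
|\psi(X\oplus X)|\le C\min\left(\|X\|_{C^1},\frac{\|X\|_{C^0}}{\op{dist}(z,y)}\right).
\end{equation}

\subsection{The estimate}

\begin{lemma}[comparison]
\label{lem:compare}
Suppose that $f\in G_\omega$ preserves area forms $\nu_0$ and $\nu_1$ of total area one. Then
\[
|\zeta(f,\nu_1)-\zeta(f,\nu_0)|\le\osc U,\qquad U(y)=\int_Su_f(z,y)\,(\nu_1-\nu_0)(dz).
\]
\end{lemma}

\begin{proof}
Let $\nu_s=(1-s)\nu_0+s\nu_1$ and $\eta=\eta_{\nu_1}-\eta_{\nu_0}$. Let $g_s$ be the flow of the vector field $V_s$ defined by $\nu_s(V_s,\cdot)=-\eta$. Then $g_s^*\nu_s=\nu_0$.

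Since $f$ preserves each $\nu_s$, the isotopy $g_s'=f^{-1}g_sf$ is obtained in the same way from the primitive $f^*\eta$. By \eqref{eqn:pullback}, $f^*\eta=\eta+dU$. In particular $U$ is smooth. It follows that $g_s^{-1}g_s'$ is the Hamiltonian isotopy for $\nu_0$ generated by $-U\circ g_s$. Its endpoint is $(g_1^{-1}fg_1)^{-1}f$. The Lipschitz bound (S2) passes to the homogenization, so
\[
|\zeta(f,\nu_0)-\zeta(g_1^{-1}fg_1,\nu_0)|\le\osc U .
\]
By naturality, the second term on the left is $\zeta(f,\nu_1)$.
\end{proof}

\section{The invariants of a weighted braid}
\label{sec:braids}

We will use Moser's theorem in the following relative form. Suppose that a diffeomorphism is the identity near a closed set with connected complement. Then it can be isotoped, relative to that set, so as to preserve a given area form. The same holds for paths of diffeomorphisms, keeping area-preserving endpoints fixed.

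\subsection{Independence of choices}

\begin{lemma}
\label{lem:defined}
\begin{description}
\item{(a)} The limit $Z(f,a)$ exists and depends only on the class $f\in\Gamma(P)$ and on $a$. It is continuous in $a$, and $Z(f,ta)=tZ(f,a)$ for $t\ge0$.
\item{(b)} For $p\in P$ we have $\lim_{\eps\to0}B(f,\omega_\eps,p)=b(f,a,p)$. In particular \eqref{eqn:b} does not depend on the factorization of $f$.
\end{description}
\end{lemma}

\begin{proof}
If $a=0$, both limits are zero by scaling. So assume that $|a|>0$.

(a) Fix a representative $f$. By Lemma~\ref{lem:compare}, $\zeta(f,\nu)$ is a Lipschitz function of the invariant area form $\nu$ of total area one, with respect to the total variation norm. Applying this to the forms $\omega_\eps/(|a|+\eps)$ shows that the limit exists and is continuous in $a$. The scaling property is clear.

We now vary the choices. Two choices of $\sigma_p$ in $U_p$ give forms $\omega_\eps$ which differ by a diffeomorphism supported in $U_p$. This diffeomorphism commutes with $f$, so $\zeta(f,\omega_\eps)$ is unchanged. In particular we are free to shrink the disks $U_p$.

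Two choices of $\omega$ differ by a diffeomorphism which is isotopic to the identity through maps fixing $P$. Conjugation by it does not change the class of $f$ in $\Gamma(P)$. So it remains to compare two representatives $f$ and $f'$ preserving the same $\omega$. Then $f^{-1}f'$ is the endpoint of a path in $G_\omega$ which is the identity on the disks $U_p$, after shrinking them. This path is generated by a Hamiltonian $K_t$ which is constant on each $U_p$. With respect to $\omega_\eps$ the same path is generated by $\eps K_t$. By (S2), $\zeta(f,\omega_\eps)-\zeta(f',\omega_\eps)=O(\eps)$.

(b) For $f$ and $f'$ as in the last paragraph, we also have $B(f^{-1}f',\omega_\eps,p)=O(\eps)$. Since $B(\cdot,\omega_\eps,p)$ is a homomorphism, it suffices to treat a standard twist $T_\alpha$ supported in an annulus disjoint from the disks $U_p$. This annulus has $\omega_\eps$-area $O(\eps)$.

Let $I$ be the side of $\alpha$ not containing $p$. Extend the action-angle coordinates of the annulus over $I$, and let $\rho$ be the enclosed $\omega_\eps$-area. Then $T_\alpha$ is generated by a function of $\rho$ which has slope $-1$ inside the annulus and vanishes outside it. The integral of this function is $a(I)^2/2+O(\eps)$. After subtracting the mean, we find that $p$ has action $-a(I)^2/(2|a|)+O(\eps)$ and rotation number zero.
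\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(a) and (b)}

The first assertion of (a) follows from the homogeneity of $\zeta$. The second follows from Lemma~\ref{lem:defined}(a), since a representative for $P$ is also a representative for any subset of $P$.

To prove (b), choose $\omega$ so that $V$ has area less than $1/2$. By the relative Moser theorem we may assume that $f$ and $g$ preserve $\omega$, while still satisfying the hypotheses on their supports. They commute, so
\[
\zeta(fg,\omega_\eps)=\zeta(f,\omega_\eps)+\zeta(g,\omega_\eps).
\]
The $\omega_\eps$-area of $V$ is less than $(|a|+\eps)/2$. Thus by \eqref{eqn:calabi} and Lemma~\ref{lem:defined}(b), the last term converges to $b(g,a,x)$.

The forms \eqref{eqn:omegaeps} for $a$ and for $\bar a$ differ by a diffeomorphism supported in $V$, which commutes with $f$. Hence the first term on the right converges to $Z(\bar f,\bar a)$.
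\qed

\section{Pseudo-Anosov classes}
\label{sec:pA}

In this section we prove Theorem~\ref{thm:main}(c). Let $f_0$ be a pseudo-Anosov homeomorphism as in the introduction, with stretch factor $\lambda>1$.

\subsection{A smooth model}

We smooth $f_0$ by slowing it down near $P$, in the spirit of Gerber and Katok \cite{gk}. Away from $P$ there are flat coordinates $(\xi_1,\xi_2)$ in which $f_0$ has derivative $\pm\op{diag}(\lambda,\lambda^{-1})$. At $p\in P$ the flat metric has a cone point of angle $n\pi$, where $n=n_p$. Let $(\varrho,\varphi)$ be flat polar coordinates at $p$, and define new polar coordinates $(r,\vartheta)$ by
\[
\varrho=\sqrt{2/n}\;r,\qquad\varphi=n\vartheta/2 .
\]
These extend the smooth structure over $p$, and the flat area form becomes the smooth form $r\,dr\wedge d\vartheta$. We scale it to have total area one and take it as $\omega$. The resulting smooth sphere is identified with $S$ by a diffeomorphism which is topologically isotopic to the identity relative to $P$.

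Since $f_0$ fixes the prongs, near $p$ it is the time-one map of the flow of
\[
H=\xi_1\xi_2\log\lambda=\frac{\log\lambda}{n}\,r^2\sin n\vartheta .
\]
So for some $R>0$, the mapping torus of $f_0$ contains disjoint tubes $\{r\le R\}\times S^1$, one for each $p$, in which the suspension vector field is $\partial_t+X_H$.

Given $0<\delta<R$, choose a nondecreasing smooth function $\chi(r)$ which equals $0$ for $r\le\delta/2$ and $1$ for $r\ge\delta$. In each tube replace $H$ by
\[
K=\chi(r)H .
\]
Let $f_\delta$ be the return map of the new flow. It is smooth, it preserves $\omega$, and it is the identity near the disks $U_p=\{r\le\delta/4\}$. The flow of $K$ preserves each ray $\sin n\vartheta=0$, so $f_\delta$ represents the untwisted class of $f_0$.

By construction, the mapping tori of $f_\delta$ and $f_0$ are the same manifold $Y$. Let $L\subset E$ be the unstable line field of $f_0$. It is defined on the complement of the circles corresponding to $P$, and has index $1-n_p/2$ around the circle $p$. For a fixed point $x\notin P$ of $f_\delta^k$, let $\theta_L(x)$ be the rotation number of the linearized flow relative to $L$, over the time interval $[0,k]$.

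\begin{lemma}[winding bound]
\label{lem:winding}
There is a constant $C$, depending only on $f_0$, such that
\[
|\theta_L(x)|\le\frac{Ck}{\log(R/\delta)} .
\]
\end{lemma}

\begin{proof}
Follow a line in $E$ under the linearized flow. Divide the trajectory into visits to the thin tubes $\{r<\delta\}\times S^1$ and the intervals between visits.

Between visits, the flow preserves $L$. So our line either equals $L$ or never crosses it, and it winds by less than half a turn relative to $L$.

Now consider a visit. Where $\chi=0$ the flow is $\partial_t$ and there is no winding at all. Elsewhere $K=w(r)\sin n\vartheta$ with $w>0$ and $w'>0$, so $X_K\ne0$. The linearized flow preserves $X_K$, so our line winds by less than half a turn relative to $X_K$.

It remains to compare $X_K$ with $L$. Since $K$ is conserved, the trajectory stays on one ray $\sin n\vartheta=0$ or in one open sector between two consecutive rays. On a ray there is no relative winding. In a sector the angular component of $X_K$ has constant sign, so $X_K$ winds by less than half a turn relative to $\partial_r$. The angle between $\partial_r$ and $L$ depends only on $\vartheta$, and so it has bounded variation over the sector. Thus each visit contributes a winding which is bounded independently of $\delta$ and of the length of the visit.

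Finally, along a trajectory of $X_H$ the function $r^2$ is convex and $|\dot r|\le r\log\lambda$. So a trajectory which leaves a thin tube must reach $r=R$ before its next visit, and this takes time at least $\log(R/\delta)/\log\lambda$. The total winding in time $T$ is therefore at most $C(1+T/\log(R/\delta))$. Take $T=mk$, divide by $m$, and let $m\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(c)}

Fix $p_0\in P$ and $x_0\in\partial U_{p_0}$. Let $x$ and $W$ be as in Proposition~\ref{prop:deform}, for the map $f_\delta$. Pull back $L$ to the mapping torus of $f_\delta^k$. It determines a section of $E^{\otimes2}$ which is nonvanishing away from $P$ and has degree $2-n_p$ around the circle $p$. Counting the zeroes of this section on a surface representing $W$ gives
\[
\sum_p(2-n_p)(W\cdot p)=2c_1(E|_W,\tau)+2w_\tau(x)-2w_\tau(x_0).
\]
Here $w_\tau\in\frac12\Z$ is the winding number of $L$ along the orbit with respect to $\tau$. We have $\theta_L=\theta_\tau-w_\tau$ and $\theta_L(x_0)=0$. So the above equation says that
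\[
\sum_p(n_p-2)(W\cdot p)+2\rot(W)=2\theta_L(x).
\]
By Lemma~\ref{lem:winding}, the hypothesis \eqref{eqn:hyp} holds with $d_p=n_p-2$ and $\kappa=2C/\log(R/\delta)$.

Apply Proposition~\ref{prop:deform} with $\nu=\omega_\eps$ and $t_0=t$. The forms involved are area forms because $a$ and $a'$ are nonnegative. Letting $\eps\to0$ and using Lemma~\ref{lem:defined}, we obtain
\[
\big|\big(Z(f,a')-b(f,a',p_0)\big)-\big(Z(f,a)-b(f,a,p_0)\big)\big|\le\frac{2Ct}{\log(R/\delta)} .
\]
The left side depends only on the class $f$, and not on $\delta$. Let $\delta\to0$.
\qed

\section{The recursion}
\label{sec:recursion}

\subsection{End of the proof of Theorem~\ref{thm:main}}

By Lemma~\ref{lem:defined}(a), it is enough to compute $Z(f,a)$ for integer weights. We use induction on $|a|$, starting from $Z(f,0)=0$. By rule (a) we may assume that all weights are positive.

\underline{Step 1}: Let $\mathcal C$ consist of the canonical reduction curves of $f$ together with a small circle around each point of $P$. By the Nielsen--Thurston classification \cite{fm}, some power $f^k$ has a representative which preserves each component of $S\setminus\mathcal C$. Up to twists along $\mathcal C$, it acts on each component either as the identity, or as a pseudo-Anosov map fixing all singularities and prongs. By rule (a) we may replace $f$ by $f^k$.

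\underline{Step 2}: The components of $S\setminus\mathcal C$ are the vertices of a weighted tree. Choose a median vertex $\Sigma$. This means that the disks $V_1,\ldots,V_m$ which make up $S\setminus\Sigma$ all satisfy $a(V_j)\le|a|/2$. We can write
\[
f=f'g_1\cdots g_m,
\]
where $g_j$ is supported in the interior of $V_j$ and $f'$ is supported in $\Sigma$. We absorb twists along $\partial V_j$ into $g_j$, so that $f'$ is either the identity, or pseudo-Anosov on $\Sigma$ with no twisting at $\partial\Sigma$. Using rule (b) $m$ times, we obtain
\[
Z(f,a)=Z(\bar f,\bar a)+\sum_jb(g_j,a,x),\qquad x\in\Sigma .
\]
Here $(\bar f,\bar a)$ is obtained from $(f',a)$ by collapsing each $V_j$ to a point $v_j$. If $f'$ is the identity, then $Z(\bar f,\bar a)=0$ and we are done.

\underline{Step 3}: Otherwise, mark the singularities in $\Sigma$ with weight zero. Then $\bar f$ is the image, under forgetting these points, of an untwisted pseudo-Anosov class $\hat f$. The one-pronged singularities of $\hat f$ are among the points $v_j$. Each $V_j$ contains a point of $P$, so these points have weight at least one. Thus rule (c) applies with $t=1$, and gives
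\[
Z(\bar f,\bar a)=Z(\hat f,a')+b(\hat f,\bar a,v_1)-b(\hat f,a',v_1).
\]
By \eqref{eqn:EP}, $|a'|=|a|-4$, so $Z(\hat f,a')$ is known by induction. All of the terms $b$ are rational, and hence so is $Z(f,a)$.
\qed

Note that $\hat f$ need not remain pseudo-Anosov once the points with $a'_p=0$ are forgotten. If it does, it can have different singularities. The decompositions needed at each stage can be found by the algorithm of \cite{bh}.

\subsection{Examples}

Let $P=\{p_1,\ldots,p_4\}$. Let $\alpha$ and $\beta$ be curves meeting twice which enclose $\{p_1,p_2\}$ and $\{p_2,p_3\}$ respectively, and let $\Delta=T_{p_1}\cdots T_{p_4}$. By \eqref{eqn:EP}, a pseudo-Anosov class in $\Gamma(P)$ has four one-pronged singularities and no others.

\begin{example}
Let $a=(1,1,1,1)$. Rule (c) with $t=1$ removes all of the weight, so $Z=b$ on untwisted pseudo-Anosov classes. We have $b(T_\alpha)=b(T_\beta)=-1/2$ and $b(\Delta)=-3/2$, while $Z(\Delta)=-1/2$ by rule (b). If $m>0>n$, then $T_\alpha^mT_\beta^n$ is an untwisted pseudo-Anosov class. If $m,n>0$ and $mn>1$, then $T_\alpha^mT_\beta^n\Delta^{-1}$ is one. Therefore
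\[
Z(T_\alpha^mT_\beta^n,a)=\begin{cases}-(m+n)/2,&m>0>n,\\ 1-(m+n)/2,&m,n>0.\end{cases}
\]
The case $m=n=1$ is reducible. There the lantern relation and rule (b) give the value $0$, in agreement with the formula.
\end{example}

\begin{example}
Let $a=(\frac12-s,s,s,\frac12-s)$ with $0\le s\le\frac14$, and let $f=T_\alpha^2T_\beta\Delta^{-1}$. Rule (c) with $t=s$ gives $a'=(\frac12-2s,0,0,\frac12-2s)$. Forgetting $p_2$ and $p_3$ makes $f$ trivial, and \eqref{eqn:b} gives $b(f,a,p_1)=b(f,a',p_1)=0$. So $Z(f,a)=0$, and by rule (b),
\[
Z(T_\alpha^2T_\beta,a)=-\frac14+s-2s^2 .
\]
Thus the twist $T_\beta$, which by itself has $Z=-2s^2$, changes the quasimorphism of $T_\alpha^2$ to first order in $s$.
\end{example}

\section{Closing up orbits}
\label{sec:closing}

We now prove Theorem~\ref{thm:average}. Fix $\phi\in G_\omega$. For distinct points $x=(x_1,\ldots,x_N)$ with weights $a_i$ of sum one, define
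\[
e(x,a)=\sup_{y\notin\{x_1,\ldots,x_N\}}\Big|\sum_ia_iu_\phi(x_i,y)\Big| .
\]

\begin{lemma}
\label{lem:discrepancy}
If a sequence of measures $\sum a_i\delta_{x_i}$ converges weakly to $\omega$, then $\max a_i\to0$ and $e(x,a)\to0$.
\end{lemma}

\begin{proof}
Given $\epsilon>0$, there is $r>0$ such that $\omega$, and all but finitely many of the measures, give mass less than $\epsilon$ to every disk of radius $r$. This proves the first assertion.

Write $u_\phi=u'+u''$, where $u'$ is continuous on $S\times S$, and $u''$ is supported in $\{\op{dist}(z,y)<r\}$ with $|u''|\le\|u_\phi\|_\infty$. The integrals of $u'(\cdot,y)$ converge uniformly in $y$ to the integrals against $\omega$. The integrals of $u''(\cdot,y)$ are eventually at most $\epsilon\|u_\phi\|_\infty$. Since $\int u_\phi(z,y)\,\omega(dz)=0$, the second assertion follows.
\end{proof}

\begin{proposition}
\label{prop:closing}
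There is a constant $C$, depending only on $\phi$, such that for every $(x,a)$ and every return time $k$,
\[
|Z(\gamma_k(x),a)-k\zeta(\phi)|\le2\sum_{j=0}^{k-1}e(\phi^jx,a)+Ck\max_ia_i+O(1).
\]
Here $O(1)$ is bounded independently of $k$.
\end{proposition}

\begin{proof}
Two allowed choices of $h$ in \S\ref{sec:introGeneral} change $\gamma_k(x)$ by a bounded number of twists $T_{x_i}$. These can be supported where $h\phi^k$ is the identity, so they change $Z$ by $O(1)$. We may therefore use a convenient $h=h_2h_1$.

\underline{Step 1}: Let $h_1$ be generated by a Hamiltonian supported in $\bigcup D_i$ which carries each $\phi^k(x_i)$ to $x_i$. We take it from a compact family which does not depend on $k$.

Let $G$ be the germ at $x_i$ of $(h_1\phi^k)^{-1}$ in a standard Darboux chart, and let $\Lambda$ be its derivative. Then $\log\|\Lambda\|\le Ck+O(1)$. Join the identity to $\Lambda$ by the path of linear maps given by the polar decomposition. This path turns vectors by less than one turn, and it is generated by quadratic Hamiltonians of total norm at most $Ck+O(1)$. Then join $\Lambda$ to $G$ by the germs $z\mapsto G(sz)/s$. This second path is generated by Hamiltonians which vanish to third order at the origin.

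Cut off all these Hamiltonians outside a small radius $\delta$, and let $h_2$ be the resulting map. Then $f=h_2h_1\phi^k$ lies in $G_\omega$ and represents $\gamma_k(x)$. For $\delta$ small, the vector field $X_t$ generating $h_2$ satisfies
\[
\int\|X_t\|_{C^1}\,dt\le Ck+O(1).
\]
The $C^0$ norms of $X_t$ and of its Hamiltonian tend to zero with $\delta$. We choose $\delta$ small, depending on $k$. Then by (S2),
\[
\zeta(f)=k\zeta(\phi)+O(1).
\]

\underline{Step 2}: Let $\sigma=\sum a_i\sigma_{x_i}$. Apply Lemma~\ref{lem:compare} to the forms $\omega$ and $\omega_\eps/(1+\eps)$, and let $\eps\to0$. This gives
\[
|Z(\gamma_k(x),a)-\zeta(f)|\le\osc_y\int u_f(z,y)\,\sigma(dz).
\]
The left side does not depend on $\sigma$, so we may shrink the supports of the forms $\sigma_{x_i}$ as much as we like. By \eqref{eqn:cocycle}, the right side is at most
\[
\sum_{j=0}^{k-1}\osc_y\int u_\phi(z,y)\,(\phi^j_*\sigma)(dz)
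+2\|u_{h_1}\|_\infty
+\osc_y\int u_{h_2}(z,y)\,((h_1\phi^k)_*\sigma)(dz).
\]

\underline{Step 3}: In the $j^{th}$ term of the sum, a point $y$ is close to at most one of the points $\phi^j(x_i)$. The contributions of the other points converge uniformly in $y$ as the supports shrink. So in the limit this term is at most
\[
2e(\phi^jx,a)+4\|u_\phi\|_\infty\max a_i .
\]
The middle term is $O(1)$.

For the last term, use \eqref{eqn:cartan} and \eqref{eqn:psiBound}, ignoring the additive constant. Let $z$ be near $x_i$. If $y\in D_i$, then $|u_{h_2}(z,y)|\le Ck+O(1)$. If $y\notin D_i$, then $|u_{h_2}(z,y)|\le1$ for $\delta$ small. Since $y$ lies in at most one $D_i$, the last term is at most $Ck\max a_i+O(1)$. Adding these bounds proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:average}]
(b) For an invariant weighted set, $e(\phi^jx,a)=e(x,a)$ for all $j$. So the claim follows from Proposition~\ref{prop:closing} and Lemma~\ref{lem:discrepancy}.

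(a) Let $e_N(x)=e(x,1/N)$. This is a measurable function on $S^N$ bounded by $\|u_\phi\|_\infty$. By Birkhoff's theorem, its time averages under the diagonal action of $\phi$ converge almost everywhere to a function $e_N^*$ with the same integral. By Proposition~\ref{prop:closing}, the required inequality holds with
\[
E_N=2e_N^*+C/N .
\]
The empirical measures of a sequence of independent random points converge weakly to $\omega$ almost surely. So $\int e_N\to0$, by Lemma~\ref{lem:discrepancy} and dominated convergence.
\end{proof}

\section{Concluding remarks}
\label{sec:conclusion}

1. Rule (c) moves the class of the area form in the direction of the canonical class of the fiber, represented by the divisor of the quadratic differential of the pseudo-Anosov map. When a coefficient reaches zero, one passes to a simpler model and continues. This resembles the use of successive adjoint systems in the study of rational surfaces, although no such connection is used above.

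2. Since a spectral selector exists, the function computed in \S\ref{sec:recursion} is a quasimorphism on $\Gamma(P)$, with defect at most a constant times $|a|$ regardless of the number of strands. We do not know how to deduce this directly from the rules of Theorem~\ref{thm:main}. Such a deduction would be the main step in a construction of $\zeta$ which avoids holomorphic curves entirely.

3. Our argument does not compute the spectral invariants of periodic Floer homology in degree $d>1$. There the relative index of \cite{hu} contains the intersection term $Q_\tau$ as an independent quantity. A bound on the index therefore does not bound the Chern class term, as the proof of Proposition~\ref{prop:deform} requires. For the link spectral invariants of \cite{cghmss}, which have an extra parameter weighting the diagonal, we expect a version of rule (c) in which this parameter moves together with the weights. We have not proved this.

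\end{document}
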